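# The Nesterenko–Suslin and norm residue isomorphisms for every semi-local ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoobler extended the Merkurjev–Suslin theorem to all semi-local rings. We prove the corresponding theorem in every degree. We deduce it from an integral statement: the improved Milnor $K$-group $\widehat K^M_n(A)$ of any semi-local ring is the motivic cohomology group $H^n_{\rm mot}(A,\mathbb Z(n))$. We also prove the Gersten conjecture for Milnor $K$-theory with arbitrary finite coefficients on smooth schemes over an excellent discrete valuation ring.

## 1. Results

Rings are commutative, and semi-local rings need not be noetherian. A ring is **large** if it is semi-local and its residue fields at maximal ideals are infinite. The ring $K^M_*(R)$ is the tensor algebra of $R^\times$ modulo the relations $\{a,1-a\}=0$.

Let $A$ be semi-local. A polynomial over $A$ is *primitive* if it is nonzero modulo every maximal ideal. Inverting the primitive polynomials gives large rings $A(t)$ and $A(t_1,t_2)$. Following Gabber and Kerz [Ke2], put
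$$\widehat K^M_n(A)=\operatorname{eq}\big(K^M_n(A(t))\rightrightarrows K^M_n(A(t_1,t_2))\big).$$
This group equals $K^M_n(A)$ if $A$ is large, and it equals Quillen's $K_2(A)$ if $n=2$ (see Lemma 2.2).

Let $H^*_{\rm mot}$ denote the motivic cohomology of Elmanto–Morrow and Bouis [EM, B1]. On smooth schemes over a field or a Dedekind ring it is given by Bloch's higher Chow groups.

**Theorem A.** *For every semi-local ring $A$ and every $n\ge1$ there is a natural isomorphism*
$$\widehat K^M_n(A)\xrightarrow{\ \sim\ }H^n_{\rm mot}(A,\mathbb Z(n))$$
*sending a symbol to the product of the classes of its entries.*

**Theorem B.** *For every semi-local ring $A$, every integer $m\geq 1$ invertible in $A$, and every $n\ge1$, the Galois symbol is an isomorphism*
$$\widehat K^M_n(A)/m\xrightarrow{\ \sim\ }H^n_{\text{ét}}(A,\mu_m^{\otimes n}).$$

**Theorem C.** *Let $m,n\ge1$ be arbitrary.*

1. *If $V$ is a semi-local principal ideal domain with fraction field $K$, then $\widehat K^M_n(V)/m\to K^M_n(K)/m$ is injective.*
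2. *If $A$ is a local ring of a smooth scheme over an excellent discrete valuation ring, then the following Gersten complex is exact:*
$$0\to\widehat K^M_n(A)/m\to K^M_n(\operatorname{Frac}A)/m\to\bigoplus_{\operatorname{ht}\mathfrak p=1}K^M_{n-1}(\kappa(\mathfrak p))/m\to\cdots.$$

### Previous results

For fields, Theorem A is due to Nesterenko–Suslin and Totaro [NS, T], and Theorem B is the theorem of Merkurjev–Suslin, Rost and Voevodsky [V]. Hoobler's theorem [H] is the case $n=2$ of Theorem B.

In equal characteristic, Kerz proved the Gersten conjecture for Milnor $K$-theory, and Theorem B for semi-local rings containing an infinite field [Ke1]. He treated finite residue fields in [Ke2]. Elmanto and Morrow proved Theorem A for local rings containing a field [EM, Theorem 7.12].

In mixed characteristic and arbitrary degree, the best results I know are these.

- Lüders proved that the Galois symbol is *surjective* for local algebras over an excellent discrete valuation ring whose residue characteristic is prime to $m$ [Lü2].
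- Lüders reduced the smooth Gersten conjecture to injectivity for a discrete valuation ring. He obtained Theorem C(2) for $m$ prime to $(n-1)!$; see [Lü1, Introduction].
- Lüders and Morrow computed Milnor $K$-theory modulo $p^r$ for *$p$-henselian* local rings, and proved the mod $p^r$ Gersten conjecture Nisnevich locally [LM].
- Bouis proved Theorem A *modulo $m$* for *henselian local* rings [B2, §2.2]. The introduction to [B2] states the expectation that the integral result holds for all local rings, and notes that even the smooth case is open.

### What is new

Theorem B gives injectivity in all degrees with no base field. Theorem A confirms Bouis's expectation and extends it to semi-local rings. Theorem C removes both the henselian hypothesis and the restriction on $m$. We do not prove integral Gersten injectivity.

As in Gillet–Levine [GiL] and [Lü1], we reduce from smooth rings to principal ideal domains (§4). We pass from smooth rings to arbitrary ones by Hoobler's henselization method, in its modern form using left Kan extension [LM, EM] (§5). The main step is the case of principal ideal domains (§6). Our choice of a uniformizer there as a norm is inspired by Gillet [Gi]. The last step shows that a kernel is both divisible and of bounded exponent; an argument of this kind is used for $K_2$ in [Li].

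## 2. Milnor K-theory

Write $k_n=K^M_n/m$ for a fixed $m\ge0$; the value $m=0$ is allowed. We use the following known facts.

**(K1)** In a localization of a large ring, $\{a,-a\}=0$ and $\{a,b\}=-\{b,a\}$ [Ke1, Lemma 2.2].

**(K2)** If $R$ is large, then $K_2^M(R)=K_2(R)$ [vdK]. Since $K_*^M$ is a quadratic algebra, it follows that $K^M_n$ commutes with finite products of large rings for $n\ge1$. If $V$ is a large PID with fraction field $K$, then $K_2(V)$ is the kernel of the tame symbols on $K_2(K)$. See [DS]; this also follows from Quillen's localization sequence, since symbols of the residue fields lift.

**(K3)** If $R$ is large, then $(n-1)!$ kills the kernel of $K^M_n(R)\to K_n(R)$ [NS, Gu].

**(K4)** Let $R_0\subset R$ be an extension of large regular domains inducing a bijection on maximal ideals. Let $0\ne f\in R_0$ satisfy $R_0/f=R/f$. Then
$$k_n(R_0)\to k_n(R)\oplus k_n(R_0[1/f])\to k_n(R[1/f])\to0$$
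is exact. This is Kerz's co-Cartesian square [Ke1, Theorem 3.1], reduced modulo $m$.

**Lemma 2.1.** *Let $\pi$ be a prime element of a large domain $R$, and put $U=R^\times\cap(1+\pi R)$.*

*(a) The group $U$ is generated by its elements $1-\pi a$ with $a\in R^\times$, and $K^M_*(R/\pi)=K^M_*(R)/(U)$.*

*(b) There is an exact sequence*
$$K^M_n(R)\to K^M_n(R[1/\pi])\xrightarrow{\partial}K^M_{n-1}(R/\pi)\to0,$$
*where $\partial(x+\{\pi\}y)=\bar y$ for $x,y\in K_*^M(R)$.*

*Proof.* (a) Given $1-\pi a\in U$, choose $b$ such that $b$, $a-b$ and $1-\pi b$ are units. Then $1-\pi a=(1-\pi b)(1-\pi c)$ with $c=(a-b)/(1-\pi b)$. The second assertion holds because units, and pairs of units $(a,1-a)$, lift from $R/\pi$ by the Chinese remainder theorem.

(b) We use Serre's construction. Let
$$\mathcal S=K^M_*(R)\oplus\Pi K^M_*(R)$$
be the graded-commutative ring with $\deg\Pi=1$ and $\Pi^2=\Pi\{-1\}$. Define $z:R[1/\pi]^\times\to\mathcal S_1$ by $z(\pi^rv)=r\Pi+\{v\}$ for $v\in R^\times$. Then $z(a)z(-a)=0$.

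By exchanging $a$ and $1-a$, or by using $1-a=-a(1-a^{-1})$, we see that each product $z(a)z(1-a)$ is zero or has the form
$$\pm z(\pi^rv)\{1-\pi^rv\},\qquad r>0,\quad 1-\pi^rv\in U.\tag{1}$$
Thus $z$ induces a ring map $K^M_*(R[1/\pi])\to\mathcal S/(U)$. Let $\partial$ be the coefficient of $\Pi$. Every element of $K^M_n(R[1/\pi])$ has the form $x+\{\pi\}y$. Exactness follows from (a) and the identity $\{\pi,1-\pi a\}=-\{a,1-\pi a\}$. ∎

Let $A$ be a large regular domain, so $A$ is factorial. Call a polynomial in $A[t]$ **good** if its leading coefficient is a unit. A good irreducible polynomial $\pi$ has a residue map $\partial_\pi$, defined using the semi-local ring $\mathcal O_\pi$ of $A[t]$ along $\pi=0$.

Let $A[s]_0$ be the localization of $A[s]$ at the polynomials with unit constant term. With $t=1/s$, the ring $A[s]_0[1/s]$ is $A[t]$ with all good polynomials inverted. The prime $s$ defines a residue map $\partial_\infty$.

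**(K5)** Let $\pi_0,\dots,\pi_r$ be good, irreducible and pairwise comaximal. Let $\xi$ be a formal sum of symbols of length $n+1$ with entries in $A^\times\cup\{\pi_0,\dots,\pi_r\}$. If $\partial_{\pi_j}\xi=0$ in $k_n(A[t]/\pi_j)$ for all $j$, then $\partial_\infty\xi=0$ in $k_n(A)$.

Indeed, $\xi$ defines an element of the middle term of Kerz's split exact sequence [Ke1, §4]
$$0\to K^M_{n+1}(A)\to K^t_{n+1}(A)\to\bigoplus_\pi K^M_n(A[t]/\pi)\to0.$$
Hence $\xi$ comes from $A$ modulo $m$.

**Lemma 2.2** (compare [Ke2]). *Let $\Phi$ be a functor from rings to abelian groups commuting with filtered colimits, and let $A$ be semi-local. The map*
$$\Phi(A)\to\operatorname{eq}\big(\Phi(A(t))\rightrightarrows\Phi(A(t_1,t_2))\big)$$
*is bijective in each of the following cases.*

*(a) The ring $A$ is large.*

*(b) For each monic $q\in\mathbb Z[z]$ whose discriminant is invertible in $A$, there are compatible maps $\operatorname{Tr}:\Phi(R[z]/q)\to\Phi(R)$ for $R=A$ and $R=A(t)$, with $\operatorname{Tr}\circ\operatorname{res}=\deg q$.*

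*Proof.* An element of the kernel dies over $A[t,1/g]$ for some primitive $g$. An element $x$ of the equalizer is defined over some $A[t,1/g]$ and satisfies $x(t_1)=x(t_2)$ over $A[t_1,t_2,1/G]$, where $G$ is a primitive multiple of $g(t_1)g(t_2)$.

In case (a), choose $c\in A$ with $g(c)$ a unit, respectively with $G(t,c)$ primitive. Specializing at $c$ shows that the first element is zero and that $x=x(c)$.

In case (b), let $q$ have degree $d$ and be irreducible modulo $2$ and modulo each positive residue characteristic of $A$. Its roots have degree $d$ over each relevant prime field. So for all sufficiently big $d$, the element $c=z$ of $A'=A[z]/q$ has the required property. Since $A'(t)=A(t)[z]/q$, applying $\operatorname{Tr}$ proves both assertions after multiplication by $d$. Now use two consecutive values of $d$. ∎

## 3. Motivic cohomology

Unless a base is specified, *essentially smooth* means a localization of a smooth $\mathbb Z$-algebra, and *ind-smooth* means a filtered colimit of smooth $\mathbb Z$-algebras. A connected ind-smooth ring is a domain.

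Let $\Lambda$ be $\mathbb Z$ or $\mathbb Z[\zeta_\ell]$. A **vertical PID** over $\Lambda$ is a large PID, possibly a field, which is essentially smooth over $\Lambda$ and whose nonzero primes all have positive residue characteristic. These primes are generic points of closed fibres.

Write $\mathbb Z(n)(R)$ for the complex represented by Spitzweck's oriented ring spectrum [S], and $H^{i,n}(R)$ for its cohomology. We use the following known facts.

**(M1)** This theory is homotopy invariant, satisfies Nisnevich descent, and commutes with filtered colimits. On ind-smooth algebras over a field or over $\Lambda$ it agrees with $\mathbb Z(n)^{\rm mot}$, naturally and multiplicatively [EM, BEM, B1, BK]. For such rings $H^{1,1}(R)=R^\times$ and $H^{0,1}(R)=0$.

**(M2)** Smooth divisors in essentially smooth schemes have localization sequences. Projective maps between such schemes have push-forwards. These are functorial, satisfy the projection formula and transversal base change, and include the Gysin maps of the localization sequences [D, DJK].

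Pulling back the purity isomorphism for $\{0\}\subset\mathbb A^1_{\mathbb Z}$ gives a map, natural in the $\mathbb Z[T]$-algebra $R$,
$$\mathbb Z(n-1)(R/T)[-2]\to\operatorname{fib}\big(\mathbb Z(n)(R)\to\mathbb Z(n)(R[1/T])\big).\tag{2}$$
It is an equivalence if $R$ is ind-smooth over $\mathbb Z[T]$. It is also an equivalence if $R$ is a vertical PID and $T$ is a prime element, by purity for closed fibres over a Dedekind ring [Le, S, FS]. The residue is linear over $H^{*,*}(R)$ up to sign, and is normalized by $\partial(\{T\}\alpha)=\alpha|_{T=0}$.

**(M3)** For a field $\kappa$, we have $K^M_n(\kappa)=H^{n,n}(\kappa)$ [NS, T], and $H^{i,n}(\kappa)=0$ for $i>n$. In characteristic $p$, we have $H^i(\kappa,\mathbb Z/p^r(n))=0$ for $i\ne n$ [GeL].

**(M4)** If $R$ is ind-smooth over $\mathbb Z[1/m]$, then $H^i(R,\mathbb Z/m(n))=H^i_{\text{ét}}(R,\mu_m^{\otimes n})$ for $i\le n$, compatibly with products [Ge, Theorem 1.2], [V].

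**(M5)** For $R$ essentially smooth over $\Lambda$, there is a multiplicative spectral sequence from motivic cohomology to $K$-theory [Le, Ba, BEM]. If $H^{i,n}(R)=0$ whenever $i>n$, its edge maps form a ring map $\bigoplus_nH^{n,n}(R)\to K_*(R)$. On units this is the usual map, up to sign.

**(M6)** On all rings, $\mathbb Z(n)^{\rm mot}$ commutes with filtered colimits [B1]. The functors $\tau^{\le2n}\mathbb Q(n)^{\rm mot}$ and $\tau^{\le n}\mathbb Z/p(n)^{\rm mot}$, for $p$ prime, are left Kan extended from smooth $\mathbb Z$-algebras [B2, Lemma 2.2 and Proposition 2.7].

Over $\mathbb Z[a,1/a,1/(1-a)]$, the class $\{a\}\{1-a\}$ has zero residues at $0$ and $1$. It is therefore a constant $c$, and
$$c=\partial_0(\{a\}\{a\}\{1-a\})=\pm\partial_0(\{a\}\{a\})\{1\}=0.$$
So there is a natural ring map
$$h:K^M_*(R)\to\bigoplus_nH^{n,n}(R).$$
It commutes with residues. We call classes in its image **symbolic**.

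## 4. Removing horizontal divisors

In mixed characteristic, divisors such as $t=0$ and $t=p$ meet along a whole component of their special fibres, so general position does not separate them. The next lemma avoids this problem by changing the entries of the symbols.

**Lemma 4.1.** *Let $A$ be a large regular domain. If $x\in k_n(A[s]_0)$ dies in $k_n(A(s))$, then $x(0)=0$ in $k_n(A)$.*

*Proof.* Put $t=1/s$. Expand $x$ multilinearly into a formal sum $\tilde x$ of terms $\pm\{a_1,\dots,a_n\}$ with $a_i\in A[t]$ good. Choose a nonconstant monic $D$ divisible by each product $a_1\cdots a_n$ that occurs. Choose a primitive multiple $F$ of $D$ such that $\tilde x=0$ in $k_n(A[t,1/F])$.

We show that $\deg(D)\,x(0)=0$. The same then holds for $tD$, which proves the lemma.

*Step 1: generic polynomials.* We will repeatedly replace the current coefficient ring $A'$ by $A'(\nu)$, with $\nu$ a new indeterminate. This is injective on $k_n$ by Lemma 2.2.

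Let $a\in A'[t]$ be good. If $a$ is constant, then $1-\nu^{\pm1}a$ is a unit of $A'(\nu)$. Otherwise it is good, and it is irreducible by Gauss's lemma because it is linear in $\nu^{\pm1}$. Modulo each maximal ideal $\mathfrak mA'(\nu)$, its roots are transcendental over $A'/\mathfrak m$. Hence it is comaximal with every primitive polynomial of $A'[t]$.

*Step 2: rewriting.* Begin with $A'=A(\lambda)$ and $w=1-\lambda D$. We maintain a list of good irreducible polynomials which are comaximal with each other and with $F$. Initially the list consists of $w$. Call an entry *admissible* if it is on the list or is a unit of $A'$. A symbol has *type $r$* if it has the form
$$\{v,a_1,\dots,a_r,z_1,\dots,z_{n-r}\},\qquad v=1-a_1\cdots a_rc,$$
where $c$ is good, the $a_i$ are good divisors of $D$, and $v$ and the $z_i$ are admissible. Every term of $\{w\}\tilde x$ has type $n$.

Given a term of type $r>0$, adjoin a new $\nu$ and put
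$$a=\nu a_1,\qquad b=\nu^{-1}a_2\cdots a_rc,$$
so that $v=1-ab$. Add to the list those of $1-a$ and $1-b$ that are nonconstant. By Step 1 they are comaximal with $F$ and with the earlier members. They are also comaximal with each other. Indeed, a common root modulo a maximal ideal would be a root of $v$, hence algebraic over the previous residue field.

We now use an identity of Dennis–Stein type. From $(1-a)/v+a(1-b)/v=1$ we get $\{v,a\}=\{(1-a)/v,(1-b)/v\}$, and therefore
$$\{v,a_1\}=-\{1-b,1-a\}+\{v,1-a\}-\{v,1-b\}-\{v,-\nu\}.\tag{3}$$
Both $v$ and $1-b$ have the form $1-a_2\cdots a_rc'$ with $c'$ good. So, after reordering entries, (3) replaces our term by four terms of type $r-1$.

After finitely many steps we obtain a ring $A'$, a list $w=\pi_0,\pi_1,\dots,\pi_N$, and a formal sum $\xi$ of symbols with admissible entries. By (K1), the equality $\xi=\{w\}\tilde x$ holds over each $A'[t]$-algebra which is a localization of a large ring and in which $D$ and all the $\pi_j$ are invertible. In particular, it holds over $\mathcal O_{\pi_j}[1/\pi_j]$ and over $A'[s]_0[1/s]$.

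*Step 3: residues.* For $j>0$, all entries of $\{w\}\tilde x$ are units of $\mathcal O_{\pi_j}$, so $\partial_{\pi_j}\xi=0$. The residue $\partial_w\xi$ is the image of $\tilde x$ in $k_n(A'[t]/w)$. It vanishes because $F$ is invertible modulo $w$. Finally, $w$ is $s^{-\deg D}$ times a unit of $A'[s]_0$. Hence (K5) gives
$$0=\partial_\infty\xi=-\deg(D)\,x(0).\qquad∎$$

**Lemma 4.2.** *Let $A$ be a large essentially smooth domain and let $\alpha\in H^{i,n}(A[s]_0)$. If $\alpha$ becomes zero over $A(s)$, then $\alpha(0)=0$. If $i=n$ and $\alpha$ becomes symbolic over $A(s)$, then $\alpha(0)$ is symbolic.*

*Proof.* Spread $\alpha$ out to $Y=\operatorname{Spec}A[s,1/a]$, where $a(0)=1$. The hypothesis then holds on $Y[1/f]$ for some primitive $f$.

Choose $N>\deg a$ and elements $c_0=0,c_1,\dots,c_{N-1}$ of $A$ with unit differences, such that $a(c_j)f(c_j)$ is a unit for $j>0$. Put $g=\prod_j(s-c_j)$. Since $g$ and $a$ are comaximal,
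$$A[u,s]/(g-ua)=A[s,1/a].$$
Thus $\varphi=g/a:Y\to\mathbb A^1_A$ is finite and flat, and it is étale over $0$. For $c\in A$ avoiding finitely many values in each residue field, $B=A[s]/(g-ca)$ is étale over $A$ and $f\in B^\times$.

By homotopy invariance, $\varphi_*\alpha$ has the same value at $0$ and at $c$. Base change gives
$$\alpha(0)=\operatorname{Tr}_{B/A}(\alpha|_B)-\sum_{j>0}\alpha(c_j).$$
This proves the first assertion. For the second, it suffices to show that $\operatorname{Tr}_{B/A}$ preserves symbolic classes whenever $B=A[t]/b$ is étale and $b$ is good. We induct on $d=\deg b$. The case $d=1$ is trivial.

Let $d\ge2$. Every unit of $B$ is a product of two units represented by good separable polynomials of degree $d-1$, each comaximal with any prescribed finite set of good polynomials. Indeed, over each residue field these conditions define a dense open subset $\Omega$ of the unit group, which is open in affine $d$-space. For a unit $v$, the set $\Omega\cap v\Omega^{-1}$ has a rational point, and these points lift simultaneously to $B$.

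By multilinearity, we may therefore consider a symbol $\{b_1,\dots,b_n\}$ in which the $b_j$ are such polynomials and $b,b_1,\dots,b_n$ are pairwise comaximal. The class $h\{b,b_1,\dots,b_n\}$ is defined on the complement of a divisor in $\mathbb P^1_A$ that is finite étale over $A$. By (M2), the transfers of its residues sum to zero. The residue along $b=0$ is our symbol. The residues along $b_j=0$ and at infinity are symbolic. The induction hypothesis finishes the proof. ∎

**Proposition 4.3.** *Let $S$ be a smooth $\mathbb Z$-algebra and $f\in S$. Let $y:S\to A$ be a map to a large essentially smooth domain. For each maximal ideal $\mathfrak m$ of $A$, assume that $f$ is nonzero on the component through $y^{-1}\mathfrak m$ of the fibre of $\operatorname{Spec}S\to\operatorname{Spec}\mathbb Z$.*

*(a) An element of $k_n(S)$ or $H^{i,n}(S)$ which dies over $S[1/f]$ dies over $A$.*

*(b) An element of $H^{n,n}(S)$ which is symbolic over $S[1/f]$ is symbolic over $A$.*

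*Proof. Reduction to a curve.* The map $y$ defines a section of the smooth $A$-scheme $\operatorname{Spec}(S\otimes A)$. In the semi-local ring along this section, choose étale coordinates $z_1,\dots,z_d$ generating its ideal. If $d=0$, then $y(f)$ is a unit and there is nothing to prove.

For each $\mathfrak m$, the expansion of $f$ in $(A/\mathfrak m)[[z_1,\dots,z_d]]$ is nonzero. Since $A$ is large, a linear change of coordinates makes all these expansions nonzero on the $z_1$-axis. Let $R$ be the quotient of the semi-local ring by $z_2,\dots,z_d$, and put $J=z_1R$. Then $R$ is the semi-local ring of a smooth $A$-curve along a section, and it is a large regular domain with $R/J=A$. Replace $f$ by $fz_1^2$, so that $f\in J^2$.

*Reduction to the line.* The zero locus of $f$ is quasi-finite over $A$ at the closed points of the section. By Zariski's main theorem, $R/f$ is a semi-localization of a finite $A$-algebra $Z$. It is the semi-localization at the maximal ideals containing $J_Z=\ker(Z\to A)$, and $J_Z/J_Z^2=J/J^2$.

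By the Chinese remainder theorem, choose $\bar s\in J_Z$ generating $J_Z/J_Z^2$ and lying in none of the other maximal ideals of $Z$. Lift its image in $R/f$ to a generator $s$ of $J$. The resulting map
$$R_0:=A[s]_0\to R$$
is essentially étale, bijective on maximal ideals, and an isomorphism on $s$-adic completions.

The localization $Z\otimes_{A[s]}R_0$ of $Z$ is finite over $R_0$. Its maximal ideals are therefore those of $Z$ that contain $\bar s$, so it equals $R/f$. Since $R/(f,s)=A$, Nakayama's lemma shows that $R_0\to R/f$ is onto.

Let $\mathfrak a$ be its kernel. Then $\mathfrak aR=fR$, as one checks after $s$-adic completion. By faithful flatness $\mathfrak a$ is invertible, hence principal. After changing $f$ by a unit, we may assume that $f$ is a primitive polynomial in $A[s]$ and that $R_0/f=R/f$.

Now (K4) applies to $R_0\subset R$. The square formed by $R_0$, $R$, $R_0[1/f]$ and $R[1/f]$ is a limit of Nisnevich squares, so it also has a motivic Mayer–Vietoris sequence.

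*Conclusion.* In (a), these two sequences show that the class over $R$ comes from a class over $R_0$ which dies over $R_0[1/f]$. Apply Lemma 4.1 or Lemma 4.2.

In (b), let $\alpha$ be the class over $R$. By (K4), its restriction to $R[1/f]$ is $h(\xi_1)+h(\xi_2)$, with $\xi_1$ defined over $R$ and $\xi_2$ over $R_0[1/f]$. The classes $\alpha-h(\xi_1)$ and $h(\xi_2)$ glue to a class over $R_0$. Apply Lemma 4.2. ∎

**Corollary 4.4.** *(a) Every large essentially smooth domain $A$ has a localization $V$, which is a vertical PID, such that $A\to V$ is injective on $k_n$, on $H^{i,n}$, and on $\operatorname{coker}h$.*

*(b) If $P$ is large, connected and ind-smooth over $\mathbb Z[T]$, then $P\to P[1/T]$ is injective on $k_n$ and on $H^{i,n}$.*

*Proof.* (a) Each maximal ideal $\mathfrak m$ contains a unique prime $\mathfrak p$ minimal over $(\mathfrak m\cap\mathbb Z)A$. It has height at most one, and $A/\mathfrak p$ is infinite. Let $V$ be the semi-localization at these primes. Spread out and apply Proposition 4.3.

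(b) A class in the kernel comes from a connected smooth $\mathbb Z[T]$-algebra $S$ and dies over $S[1/T]$. The map $S\to P$ factors through a semi-localization $A_0$ of $S$. By Proposition 4.3, the class dies over $A_0(t)$, hence over $P(t)$. Apply Lemma 2.2(a). ∎

**Corollary 4.5.** *If $R$ is a vertical PID or a semi-local ind-smooth ring, then $H^{i,n}(R)=0$ for $i>n$.*

*Proof.* For a vertical PID, use localization, (M3), and the surjectivity of $K^M_n(\operatorname{Frac}R)\to\bigoplus_{\mathfrak p\ne0} K^M_{n-1}(\kappa(\mathfrak p))$. Corollary 4.4(a) then gives the result for large essentially smooth rings.

If $R$ is semi-local and ind-smooth, then $R(t)$ is a filtered colimit of such rings. Moreover $H^{i,n}(R)\subset H^{i,n}(R(t))$ by Lemma 2.2(b). ∎

## 5. Henselian resolutions

A **resolution** of a ring $A$ is a weak equivalence $P_\bullet\to A$ from a simplicial ring, such that each $P_j$ is ind-smooth and each $P_j\to A$ is surjective with henselian kernel. If $A$ is semi-local, large or connected, then so is each $P_j$. We write $\delta=d_0-d_1$ for the difference of the two face maps from level one to level zero.

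For $\Lambda=\mathbb Z$ or $\mathbb Z[T]$, every $\Lambda$-algebra has a functorial resolution by ind-smooth $\Lambda$-algebras. To construct it, let $G(R)$ be the henselization of the polynomial $\Lambda$-algebra on the set $R$ along the kernel of its map to $R$. Composites of henselian surjections are henselian, so $G$ is a comonad. Take $P_j=G^{j+1}(A)$. The set maps $R\to G(R)$ sending an element to its variable provide an extra degeneracy.

**Lemma 5.1.** *Let $P_\bullet\to A$ be a resolution of a semi-local ring.*

*(a) If $A$ is large, then $\pi_0K^M_n(P_\bullet)=K^M_n(A)$.*

*(b) We have $|\mathbb Z(n)(P_\bullet)|\simeq\tau^{\le n}\mathbb Z(n)^{\rm mot}(A)$. In particular, $\pi_0H^{n,n}(P_\bullet)=H^n_{\rm mot}(A,\mathbb Z(n))$.*

*Proof.* (a) Put $I=\ker(P_0\to A)$. Every lift of a unit is a unit, so $K^M_*(A)$ is the quotient of $K^M_*(P_0)$ by the elements $\{w\}$ with $w\in1+I$. Choose $v\in P_1$ with $d_0v=w$ and $d_1v=1$. Then $v$ is a unit, and $\{w\}y=\delta(\{v\}s_0y)$.

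(b) The map $P_\bullet\to A$ is a trivial Kan fibration. So $P_j$ surjects onto its matching ring relative to $A$. The kernel lies in $\ker(P_j\to A)$ and is therefore henselian. Maps from smooth algebras lift along henselian surjections [El]. Thus $\operatorname{Hom}(S,P_\bullet)\to\operatorname{Hom}(S,A)$ is a trivial Kan fibration for every smooth $S$. It follows that $|\Phi(P_\bullet)|\simeq\Phi(A)$ for every $\Phi$ left Kan extended from smooth algebras.

By Corollary 4.5, each $\mathbb Z(n)(P_j)$ lies in degrees $\le n$, and so does their realization. Let $C$ be the cone of $|\mathbb Z(n)(P_\bullet)|\to\mathbb Z(n)^{\rm mot}(A)$. By (M6), the complexes $C\otimes\mathbb Q$ and $C\otimes^L\mathbb Z/p$ lie in degrees $>n$. For $i\le n$, the group $H^i(C)$ is thus both torsion and torsion-free, hence zero. ∎

## 6. Principal ideal domains

We will prove the following statement by induction on $n$.

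> $\mathbf S(n)$: the map $h:K^M_n(P)\to H^{n,n}(P)$ is bijective for every large connected ind-smooth ring $P$.

It holds for $n\le1$. **Throughout this section, let $n\ge2$ and assume $\mathbf S(n-1)$.**

Let $V$ be a large PID, $\pi$ a prime element, and $\kappa=V/\pi$. Regard $V$ as a $\mathbb Z[T]$-algebra by $T\mapsto\pi$. Choose a resolution $P_\bullet\to V$ by ind-smooth $\mathbb Z[T]$-algebras, and put
$$Q_\bullet=P_\bullet/T.\tag{4}$$
Since $T$ is a nonzerodivisor on $V$ and on each $P_j$, the map $Q_\bullet\to\kappa$ is a resolution. All $P_j$ and $Q_j$ are large domains. In particular $T$ is prime in $P_j$, and $\mathbf S(n-1)$ applies to $Q_j$.

**Proposition 6.1.** *Let $V$ be any large PID, with fraction field $K$. For every $m\ge1$, the map $k_n(V)\to k_n(K)$ is injective.*

*Proof.* We may assume that $m$ is a prime power. Inverting one prime at a time, it suffices to show that an element $x\in k_n(V)$ which dies over $V[1/\pi]$ is zero.

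*The form of $x$.* Use the notation $U$, $\mathcal S$ and $z$ of Lemma 2.1. For $u\in U$, the symbol $\{\pi,u\}\in K_2(K)$ has trivial tame symbols. By (K2), it comes from a unique element $\langle\pi,u\rangle\in K_2^M(V)$. Put
$$\rho(u)=\Pi\{u\}-\langle\pi,u\rangle\in\mathcal S_2.$$
This is additive in $u$. Let $\mathfrak b$ be the ideal generated by the $\rho(u)$.

If $u=1-\pi^rv$ as in (1), then $r\langle\pi,u\rangle+\{v,u\}$ vanishes in $K_2(K)$, hence in $K^M_2(V)$. So $z(\pi^rv)\{u\}=r\rho(u)$. It follows that $z$ induces a ring map
$$K^M_*(V[1/\pi])\to\mathcal S/\mathfrak b.$$

For a generator $u=1-\pi a$ with $a\in V^\times$, we have $\rho(u)=z(\pi a)\{u\}$. The identity $z(\pi a)^2=\{-1\}z(\pi a)$ gives
$$\Pi\rho(u)=(\{-1\}-\{a\})\rho(u).$$
Hence these $\rho(u)$ already generate $\mathfrak b$ as a $K^M_*(V)$-module.

The image of $x$ in $\mathcal S/(\mathfrak b,m)$ is zero. Comparing the coefficients of $1$ and $\Pi$, we find finitely many $u_i=1-\pi a_i\in U$ with $a_i\in V^\times$, and elements $y_i\in k_{n-2}(V)$, such that
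$$x=\sum_i\langle\pi,u_i\rangle y_i,\qquad\sum_i\{u_i\}y_i=0\ \text{ in }k_{n-1}(V).\tag{5}$$

*Case 1: $m$ is invertible in $\kappa$.* By the second equation of (5), the first sum is unchanged if we keep the $u_i$ fixed and replace $\pi$ by another generator $\pi'$ of $\pi V$. We choose $\pi'$ so that every term vanishes.

By Hensel's lemma, $u_i$ has an $m$-th root $w_i\equiv1$ in the $\pi$-adic completion of $K$. Let $L$ be the finite separable extension of $K$ generated by the $w_i$. Let $W$ be the integral closure of $V$ in $L$. It is a large PID, finite over $V$, and $w_i\in W^\times$.

The embedding of $L$ in the completion determines a prime $\mathfrak q=gW$ above $\pi$, with residue field $\kappa$. Thus $\pi'=N_{L/K}(g)$ generates $\pi V$. The symbol $\{g,w_i\}$ has trivial tame symbols: $w_i\equiv1$ at $\mathfrak q$, and both entries are units at the other primes. So it lies in $K_2(W)$. The projection formula, computed in $K_2(K)$, gives
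$$\langle\pi',u_i\rangle=N_{L/K}\{g,u_i\}=m\,N_{W/V}\{g,w_i\}\in mK_2(V).$$
Hence $x=0$.

*Case 2: $m$ is a power of $p=\operatorname{char}\kappa$.* We use (4). By Lemma 5.1(b),
$$|\mathbb Z/m(n-1)(Q_\bullet)|\simeq\mathbb Z/m(n-1)(\kappa).$$
The terms on the left lie in degrees $\le n-1$. By $\mathbf S(n-1)$, their cohomology in degree $n-1$ is $k_{n-1}(Q_j)$. The spectral sequence of the realization therefore gives a surjection
$$H^{n-2}(\kappa,\mathbb Z/m(n-1))\twoheadrightarrow\pi_1k_{n-1}(Q_\bullet).$$
The source is zero by (M3).

Define $I_\bullet$ by the exact sequence
$$0\to I_\bullet\to k_{n-1}(P_\bullet)\to k_{n-1}(Q_\bullet)\to0.$$
The vanishing just proved and Lemma 5.1(a) show that
$$\pi_0I_\bullet\to k_{n-1}(V)\quad\text{is injective.}\tag{6}$$

For $\eta\in I_j$, the class $\{T\}\eta\in k_n(P_j[1/T])$ has zero residue. By Lemma 2.1 and Corollary 4.4(b), it comes from a unique element of $k_n(P_j)$. Uniqueness makes this a simplicial homomorphism $I_\bullet\to k_n(P_\bullet)$. It induces a map
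$$\theta:\pi_0I_\bullet\to k_n(V).$$

Lift $a_i$ and $y_i$ to $\tilde a_i$ and $\tilde y_i$ over $P_0$, and put
$$\eta=\sum_i\{1-T\tilde a_i\}\tilde y_i\in I_0.$$
By (5) and (6), its class in $\pi_0I_\bullet$ is zero. On the other hand, $\{T,1-T\tilde a_i\}=-\{\tilde a_i,1-T\tilde a_i\}$, so
$$\theta(\eta)=-\sum_i\{a_i,u_i\}y_i=x.$$
Hence $x=0$. ∎

**Proposition 6.2.** *If $V$ is a vertical PID over $\mathbb Z$, then $h:K^M_n(V)\to H^{n,n}(V)$ is surjective.*

*Proof.* We induct on the number of nonzero primes. The case of a field is (M3).

Let $\pi$ be a prime element and $\beta\in H^{n,n}(V)$. By induction, $\beta|_{V[1/\pi]}=h(\xi)$ for some $\xi$. Then $\partial\xi=0$ by (M3), so $\xi$ comes from $V$ by Lemma 2.1. After subtracting a symbolic class, we may assume that $\beta$ dies over $V[1/\pi]$. It then comes from $H^{n-2,n-1}(\kappa)$.

Apply (2) to the resolution in (4). We obtain a fibre sequence
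$$|\mathbb Z(n-1)(Q_\bullet)|[-2]\to|\mathbb Z(n)(P_\bullet)|\to|\mathbb Z(n)(P_\bullet[1/T])|$$
mapping to the localization sequence of $V$. On first terms this map is an equivalence, by Lemma 5.1(b). So $\beta$ lifts to a class in $H^n$ of the middle term which dies in the last term.

By Corollary 4.5 and localization, the complexes $\mathbb Z(n)(P_j)$ and $\mathbb Z(n)(P_j[1/T])$ lie in degrees $\le n$. In degree $n$, the cohomology of their realizations is thus the cokernel of $\delta$. We obtain a lift $\beta_0\in H^{n,n}(P_0)$ of $\beta$ and a class $\gamma\in H^{n,n}(P_1[1/T])$ with
$$\beta_0|_{P_0[1/T]}=\delta\gamma.$$

By $\mathbf S(n-1)$ for $Q_1$, the residue of $\gamma$ is symbolic. By Lemma 2.1 and localization, we can write $\gamma=\gamma'+h(\xi_1)$ with $\gamma'\in H^{n,n}(P_1)$ and $\xi_1\in K^M_n(P_1[1/T])$. Replace $\beta_0$ by $\beta_0-\delta\gamma'$, which still lifts $\beta$. Now
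$$\beta_0|_{P_0[1/T]}=h(\delta\xi_1).$$

The left side has zero residue. By $\mathbf S(n-1)$ for $Q_0$, the element $\delta\xi_1$ has zero residue too. So it comes from some $\xi_0\in K^M_n(P_0)$. Corollary 4.4(b) gives $\beta_0=h(\xi_0)$, and thus $\beta$ is symbolic. ∎

**Proposition 6.3.** *If $V$ is a vertical PID over $\mathbb Z$, then $h:K^M_n(V)\to H^{n,n}(V)$ is injective.*

*Proof.* Write $E(R)$ for the kernel of $h$ in degree $n$. For a vertical PID $R$, Corollary 4.5 and (M5) show that $K^M_n(R)\to K_n(R)$ factors through $h$. By (K3),
$$(n-1)!\,E(R)=0.\tag{7}$$
It suffices to show that $E(V)[\ell]=0$ for each prime $\ell$.

Let $\phi\in V[t]$ be a monic irreducible factor of the $\ell$-th cyclotomic polynomial, and put $W=V[t]/\phi$. This ring is a connected factor of $V\otimes\mathbb Z[\zeta_\ell]$, hence a vertical PID over $\mathbb Z[\zeta_\ell]$. If $x\in K^M_n(V)$ dies over $W$, then (K5) applied to $\{\phi\}x$ gives $\deg(\phi)\,x=0$. Since $\deg\phi<\ell$, it suffices to show that $E(W)[\ell]=0$. By (7), it suffices to show that $E(W)$ is $\ell$-divisible.

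*Claim: $h$ maps $K^M_n(W)[\ell]$ onto $H^{n,n}(W)[\ell]$.*

Put $W'=W[1/\ell]$ and $M_j=H^j(W,\mathbb Z/\ell(j+1))$. Localization and (M3) show that $M_j$ is unchanged when $W$ is replaced by $W'$. By (M4) and the choice of $\zeta_\ell$, there is an isomorphism of graded $K^M_*(W)$-modules
$$\bigoplus_jM_j\cong\bigoplus_jH^j(W',\mathbb Z/\ell(j)).$$
The ring $W'$ is large and essentially smooth over $\mathbb Z$. By $\mathbf S(n-1)$ and Corollary 4.5, the right side in degree $n-1$ is $K^M_{n-1}(W')/\ell$.

Let the $\pi_i$ generate the primes of $W$ above $\ell$. We have $\{\pi_i,\pi_i\}=\{\pi_i,-1\}$. For $i\ne j$, since $W$ is large, there are units $a,b\in W^\times$ with $a\pi_i+b\pi_j=1$, and so $\{a\pi_i,b\pi_j\}=0$. Hence $1$ and the $\{\pi_i\}$ generate $K^M_*(W')$ as a $K^M_*(W)$-module. It follows that
$$M_{n-1}=M_0\cdot K^M_{n-1}(W)+M_1\cdot K^M_{n-2}(W).$$

The Bockstein maps $M_{n-1}$ onto $H^{n,n}(W)[\ell]$, and it is $K^M_*(W)$-linear up to sign. Therefore
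$$H^{n,n}(W)[\ell]=H^{1,1}(W)[\ell]\cdot K^M_{n-1}(W)+H^{2,2}(W)[\ell]\cdot K^M_{n-2}(W).$$
For $W$, the map $h$ is bijective in degree one. It is also bijective in degree two, where both sides are the kernel of the tame symbols by (K2) and (M1)–(M3). This proves the claim.

Now let $x\in E(W)$. It dies in $K^M_n(\operatorname{Frac}W)$ by (M3). So $x=\ell y$ for some $y$, by Proposition 6.1. The class $h(y)$ is killed by $\ell$. By the claim, $h(y)=h(y')$ for some $y'$ with $\ell y'=0$. Thus $x=\ell(y-y')$ with $y-y'\in E(W)$. ∎

## 7. Proofs of the theorems

**Completion of the induction.** Assume $\mathbf S(n-1)$. By Propositions 6.2 and 6.3 and Corollary 4.4(a), the map $h$ is bijective in degree $n$ for every large essentially smooth domain.

Let $P$ be large, connected and ind-smooth. It is a filtered colimit of semi-local essentially smooth domains $A_i$. Then $P(t)=\varinjlim A_i(t)$, and likewise in two variables. So $h$ is bijective for $P(t)$ and $P(t_1,t_2)$, and hence for $P$ by Lemma 2.2(a). Thus $\mathbf S(n)$ holds for all $n$, and the results of §6 are unconditional.

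**Proof of Theorem A.** Suppose first that $A$ is large. By (K2), we may assume that it is connected. For its functorial resolution, Lemma 5.1 and $\mathbf S(n)$ give
$$K^M_n(A)=\pi_0K^M_n(P_\bullet)\cong\pi_0H^{n,n}(P_\bullet)=H^n_{\rm mot}(A,\mathbb Z(n)).$$
This isomorphism sends symbols to products.

For general $A$, we apply Lemma 2.2(b) to $\Phi=H^n_{\rm mot}(-,\mathbb Z(n))$. To construct the transfers, let $R$ be semi-local with the discriminant of $q$ invertible, and let $P_\bullet$ be its functorial resolution. Then $P_\bullet[z]/q$ is levelwise finite étale over $P_\bullet$, and it is a resolution of $R[z]/q$. The transfers of (M2) commute with base change, so they form a simplicial map. By Lemma 5.1(b), they induce transfers on $\Phi$ which are natural in $R$ and satisfy $\operatorname{Tr}\circ\operatorname{res}=\deg q$. Therefore
$$\Phi(A)=\operatorname{eq}\big(\Phi(A(t))\rightrightarrows\Phi(A(t_1,t_2))\big)=\widehat K^M_n(A).\qquad∎$$

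**Proof of Theorem B.** Let $P_\bullet\to A$ be a resolution. Then $m$ is invertible in each $P_j$. By Corollary 4.5, (M4), and Gabber's rigidity theorem for henselian pairs [Ga],
$$H^{n,n}(P_j)/m=H^n_{\text{ét}}(P_j,\mu_m^{\otimes n})=H^n_{\text{ét}}(A,\mu_m^{\otimes n}).$$
Take $\pi_0$ and apply Lemma 5.1(b) and Theorem A. The resulting isomorphism sends symbols to cup products of Kummer classes. By naturality for $A\to A(t)$, it is the Galois symbol. ∎

**Proof of Theorem C.** (1) The case $n=1$ is clear. For $n\ge2$, apply Lemma 2.2(b) to $H^n_{\rm mot}(-,\mathbb Z(n))/m$. With Theorem A, this shows that $\widehat K^M_n(V)/m$ injects into $K^M_n(V(t))/m$. The ring $V(t)$ is a large PID, so the latter group injects into $K^M_n(K(t))/m$ by Proposition 6.1. The composite factors through $K^M_n(K)/m$.

(2) For Bloch's motivic cohomology, Geisser proved that $H^{n+1}(A,\mathbb Z(n))=0$ and that the Gersten complex of $H^n(A,\mathbb Z/m(n))$ is exact for every $m$ [Ge, Corollaries 4.4 and 4.5], given [V]. Theorem A and [BK] identify its first term with $\widehat K^M_n(A)/m$. By (M3), the rest is the Gersten complex of Milnor $K$-theory modulo $m$. ∎

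**Remark.** For large rings, Theorem B does not need the motivic cohomology of singular schemes. The proofs in §4 through Corollary 4.4 apply to $H^i_{\text{ét}}(-,\mu_m^{\otimes n})$ over $\mathbb Z[1/m]$.

For a vertical PID over this base, both sides of the Galois symbol are the kernel of the residues on the fraction field. On the Milnor side this follows from Lemma 2.1 and Case 1 of Proposition 6.1, which does not use $\mathbf S(n-1)$. On the étale side it is Gillet's theorem [CHK, Theorem B.2.1]; see also [Lü2, §2.2].

Then [V], Corollary 4.4(a) and Lemma 2.2 give the result for large ind-smooth rings. Finally, both sides are unchanged by a henselian surjection $P\to P/I$, by [Ga] and the $m$-divisibility of $1+I$.
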